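\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Embedded CMC hypersurfaces of every genus]{Embedded constant mean curvature hypersurfaces of every genus with three or more ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

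\begin{abstract}
For all $n\ge2$, $k\ge3$ and $g\ge0$ we construct a complete, properly embedded hypersurface of constant mean curvature in $\R^{n+1}$ which has $k$ Delaunay ends and is diffeomorphic to the connected sum of $g$ copies of $\Sp^1\times\Sp^{n-1}$ with $k$ points removed. For $n\ge3$ the construction of Breiner and Kapouleas gave finitely many embedded topological types for each $k$. For $n=2$ Kleene treated $k\ge4$, and our three-ended examples complete the list of finite topological types of properly embedded surfaces of nonzero constant mean curvature in $\R^3$. The proof is a gluing construction with necks of different orders of magnitude.

MSC 53A10, 53C42.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The general framework}
A hypersurface in Euclidean space has constant mean curvature (CMC) when its area is stationary under compactly supported variations which preserve volume. We consider nonzero mean curvature and scale so that $H\equiv1$, as for the unit sphere. A basic question is which manifolds of finite topological type can be properly embedded as CMC hypersurfaces.

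For connected surfaces of genus $g$ with $k$ ends in $\R^3$ there are three classical restrictions. If $k=0$ the surface is a round sphere, by Alexandrov \cite{Al}. The case $k=1$ does not occur, by Meeks \cite{Me}. If $k=2$ the surface is one of the surfaces of revolution of Delaunay \cite{De}, by Korevaar, Kusner and Solomon \cite{KKS}, who also proved that every end converges exponentially to a Delaunay surface.

The first examples with $k\ge3$ are due to Kapouleas \cite{Ka1}, who joined spheres by Delaunay pieces arranged along a balanced graph. In the larger class of Alexandrov embedded surfaces, which may intersect themselves, every $g\ge0$ and $k\ge3$ occurs; see \cite{Ka1,MP} and the account in \cite{MPP}. Embeddedness is harder to achieve. Breiner and Kapouleas \cite{BK1} obtained a large class of embedded surfaces by using the refined method of \cite{Ka2}, and Traizet \cite{Tr} obtained embedded surfaces from planar graphs by loop group methods. The construction in \cite{BK1} realizes finitely many genera for each $k$. Kleene \cite{Kl} then constructed embedded surfaces of every genus for every $k\ge4$, starting from two chains of spheres which touch each other. This left the case of three ends.

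In $\R^{n+1}$ with $n\ge3$, the main theorem of Breiner and Kapouleas \cite{BK2} converts suitable flexible balanced graphs into CMC hypersurfaces. For $k\ge3$ it yields embedded examples, again of finitely many topological types for each $k$. We know of no earlier embedded examples in these dimensions with a fixed number of ends and unbounded topology.

\subsection*{Brief discussion of the results}
Let $M_{g,k}$ be the connected sum of $g$ copies of $\Sp^1\times\Sp^{n-1}$, or $\Sp^n$ if $g=0$, with $k$ points removed. These are the manifolds which arise from graphs, and we call $g$ the genus.

\begin{theorem}[Main Theorem]\label{main}
For all integers $n\ge2$, $k\ge3$ and $g\ge0$ there is a smooth proper embedding of $M_{g,k}$ in $\R^{n+1}$ with $H\equiv1$. Each end converges exponentially to an embedded Delaunay hypersurface, and the image is invariant under the group $O(n-1)$ which fixes a two-plane pointwise.
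\end{theorem}

Together with the three restrictions above, this answers the question completely in $\R^3$.

\begin{corollary}
There is a connected, properly embedded surface in $\R^3$ with $H\equiv1$, finite genus $g$ and $k<\infty$ ends if and only if $k\ge3$, or $g=0$ and $k\in\{0,2\}$.
\end{corollary}

For $n\ge3$ we realize every $M_{g,k}$ with $k\ge3$, but we do not decide whether other diffeomorphism types occur.

\subsection*{Outline of the approach}
The following remarks are motivation, and the proofs do not depend on them.

(1) Two chains of disjoint unit balls leaving a common ball make an angle of at least $\pi/3$. On the other hand, in a planar balanced graph with positive weights and three rays, the outer boundary of a block of cycles has only three convex corners, so their angles add up to at most $\pi$. The boundary is therefore an equilateral triangle. As its sides are straight, anything attached to them from inside must have weight zero.

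(2) We give the inner part a positive weight of lower order. A Delaunay piece with small parameter $\tau$ is longer than the corresponding chain of unit spheres by a factor $1+\eps$, where $\tau\ll\eps\ll1$. The sides of the triangle receive parameters of order $\tau$. Inside we place a trivalent tree with $g$ leaves and parameters of order $\tau\eps$. It bends the sides by angles of order $\eps$.

(3) To order $\eps$ the edges of the tree keep their lengths. Whatever the number of leaves, this imposes a single scalar condition, which determines the tension in the tree. The tension has to be positive, and also small enough that the spheres next to each corner stay apart. We achieve both by stretching the three sides unequally.

(4) We need a gluing theorem whose constants do not depend on the ratios between neck sizes. This is Theorem \ref{gluing}. Its scheme is that of \cite{Ka2,BK1,BK2}: we take from there the dislocations, the extended substitute kernel, the rate of decay along the Delaunay pieces, and the use of the balancing formula on the perturbed hypersurface. In \cite{BK2} all Delaunay parameters are comparable, so we prove the estimates anew. The separation of low and high harmonics also follows \cite{MP,Jl}. Small necks between touching spheres are used to create genus in \cite{Kl}, and ends of very small weight are attached in \cite{MPP}. The computation with the weights of the tree is a standard one in the rigidity theory of frameworks \cite{Co}.

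\subsection*{Organization of the presentation}
Section \ref{S:graphs} constructs the graphs and solves the limiting finite dimensional problem. Section \ref{S:del} treats the Jacobi operator of a Delaunay piece. Sections \ref{S:init}--\ref{S:gp} prove the gluing theorem, and Section \ref{S:main} proves the Main Theorem. Appendix \ref{S:app} contains what we need about Delaunay hypersurfaces.

\subsection*{Preliminaries}
We write $\R^{n+1}=\C\times\R^{n-1}$, and \emph{invariant} means invariant under $O(n-1)$ acting on the second factor. A dot denotes the Euclidean inner product, also in $\C$. The mean curvature is the average of the principal curvatures, and normals point outward. We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and set $\chi_j(t)=\chi(t-j)$. We also set
\[
\mu=\tfrac{n+1}2,\qquad Z_t=[t-1,t+1]\times\Sp^{n-1},
\]
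and use the product metric on $Z_t$. Outside Section \ref{S:main}, the constants $C,c>0$ depend only on $n$ unless we indicate otherwise.

\section{Finite graphs}\label{S:graphs}

A \emph{graph} consists of finitely many vertices in $\C$, together with segments joining vertices (\emph{edges}) and half-lines starting at vertices (\emph{rays}), which meet only at common endpoints. An \emph{attachment} is a pair $[p,e]$ where $p$ is an endpoint of the edge or ray $e$, and $v[p,e]$ is the unit vector pointing from $p$ along $e$. We orient every edge, and orient every ray away from its vertex. We write $v[e]$ for the direction of $e$ and $|e|$ for its length.

\subsection*{Trees in a triangle}
Let $\triangle$ be the triangle with corners $c_1=0$, $c_2=1$, $c_3=e^{i\pi/3}$, or a dilation of it. Side $j$ runs from $c_j$ to $c_{j+1}$, with indices modulo $3$. It has direction $v_j=e^{2\pi i(j-1)/3}$ and inward normal $\nu_j=iv_j$. Given \emph{strains} $\alpha=(\alpha_1,\alpha_2,\alpha_3)\in(0,\infty)^3$, we put $A_j=\alpha_j^{n-1}$, and let $S$ be the unique real linear map of $\C$ with
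\[
S(\R)\subset\R,\qquad Sv_j\cdot v_j=\alpha_j\quad(j=1,2,3).
\]

\begin{definition}
A \emph{tree in $\triangle$} is a graph without rays, contained in $\triangle$, which is a tree and has the following properties. It meets $\partial\triangle$ exactly in its leaves, no leaf is a corner, and its other (\emph{inner}) vertices are trivalent with all three angles less than $\pi$. It is \emph{admissible} if all its angles, at inner vertices and with the sides, exceed $\pi/3$.
\end{definition}

At an inner vertex $p$ the equation $\sum_e\beta_ev[p,e]=0$ determines two of the three weights as positive multiples of the third. The solutions of all these equations are therefore the multiples of one positive solution $(\beta_e)$, which we fix. We define
\[
\cV(\alpha)=\sum_e\beta_e|e|\;Sv[e]\cdot v[e],
\]
which is linear in $\alpha$. Let $h^*$ be the continuous function on $\partial\triangle$ which vanishes at the corners, is affine between consecutive corners and leaves, and whose slope jumps by
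\[
-A_j^{-1}\beta_e\,v[p,e]\cdot\nu_j<0
\]
at each leaf $p$ on side $j$, where $e$ is the edge at $p$. It is concave on each side and positive at the leaves. We can therefore define
\begin{equation}\label{lambda}
\cC(\alpha)=\sum_{\text{leaves }p}\beta_e\,h^*(p)\,v[p,e]\cdot\nu_j>0,\qquad \lambda=\cV/\cC,\qquad h=\lambda h^*.
\end{equation}
If there is no tree we put $h=0$.

\begin{definition}
Let $\vartheta_j$ be the sum of the two slopes of $h$ at $c_j$, both measured away from $c_j$. The corner $c_j$ is \emph{open} if $\sqrt3\,\vartheta_j<2\alpha_{j+1}$.
\end{definition}

Neither $\lambda$ nor $\vartheta_j$ changes when the triangle and the tree are dilated.

\begin{lemma}\label{tree}
For each $g\ge3$ there are strains $\alpha$ and an admissible tree with $g$ leaves in the unit triangle such that $\lambda>0$ and all corners are open. Moreover the edges of the tree, and the segments into which its leaves divide the sides, have rational lengths.
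\end{lemma}

\begin{proof}
For $\alpha^*=(1,\frac1{16},\frac1{16})$ we have $Sv\cdot v=(\operatorname{Re}v)^2-\frac14(\operatorname{Im}v)^2$. Join the point $c_3-\frac i{10}$ to the three sides by perpendicular segments. This tree has $\beta_e=1$ and
\[
\cV(\alpha^*)=-\tfrac14\Big(\tfrac{\sqrt3}2-\tfrac1{10}\Big)+2\cdot\tfrac1{20}\cdot\tfrac{11}{16}<0 .
\]
Call the vertical segment the stem. From each of $g-3$ distinct interior points of the stem draw a branch in the direction $e^{i\pi/12}$ until it reaches side $2$. The branches are disjoint from one another and from the two upper edges. They meet the stem and the side at the angles $5\pi/12$ and $7\pi/12$.

Now let the ascending stem turn to the left by a small angle at each of the chosen points. Keep the lengths of its pieces and the directions of all other edges, and continue those edges up to the sides. The result is an admissible tree with $g$ leaves. Normalize its weights to be $1$ on the lowest edge. As the turning angle tends to zero, they tend to $0$ on the branches and to $1$ on the other edges. Hence $\cV(\alpha^*)<0$ for a small angle, which we fix.

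Admissibility and this inequality survive small perturbations. The unit vectors of the field $\K=\mathbb Q(i\sqrt3)$ include all $z/\bar z$ with $0\ne z\in\K$, so they are dense in the circle. We may thus assume that the foot of the stem and the lengths of its pieces are rational, and that all directions lie in $\K$. The inner vertices then lie in $\K$. So do the leaves, since each is the intersection of two rational lines of the two-dimensional $\mathbb Q$-vector space $\K$. A segment whose endpoints and unit direction lie in $\K$ has length in $\K\cap\R=\mathbb Q$.

Finally $\cV(1,1,1)=\sum\beta_e|e|>0$, so $\cV$ changes sign on the segment from $\alpha^*$ to $(1,1,1)$. On this segment $\alpha_j\ge\frac1{16}$, and $h^*$ and $\cC>0$ depend continuously on $\alpha$. Choose $\alpha$ close to the zero of $\cV$, on the side where $\cV>0$. Then $\lambda$ is positive and as small as we wish, so all corners are open.
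\end{proof}

\subsection*{The graph $\Gamma$}
Fix $g\ge0$ and $k\ge3$, and suppose first that $g\ne2$. The \emph{frame} is $\partial\triangle$ if $g\ge1$, and side $1$ alone, with corners $c_1,c_2$, if $g=0$. If $g\ge3$ we add the tree of Lemma \ref{tree} and use its strains. Otherwise there is no tree and $\alpha=(1,1,1)$.

At each corner $c$ we attach a ray in the direction of
\[
f^0_c=-\sum_{\text{sides $j$ at }c}A_j\,v[c,\text{side }j].
\]
We bring the number of rays up to $k$ by attaching \emph{extra rays} at distinct rational interior points of side $1$ which are not leaves. Their arguments lie in $(-2\pi/3,-\pi/3)$ and increase strictly from left to right. The rays at $c_1,c_2,c_3$ have arguments in $[-\pi,-2\pi/3)$, $(-\pi/3,0]$ and $(\pi/3,2\pi/3)$ respectively. So the rays are disjoint and have distinct directions. We subdivide the sides at the leaves and at the feet of the extra rays. We then dilate so that all edges have even integer length at least $6$, and any two disjoint edges or rays are at distance greater than $2$. This defines $\Gamma$.

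For $g=2$ we take the graph and strains just defined for $g=1$, and add the edge of length $2$ which joins the two points of the frame at distance $2$ from $c_3$. This edge is the tree, with $\beta_e=1$, and its endpoints become vertices.

The \emph{centers} of $\Gamma$ are the points of its edges and rays at even integer distance from an endpoint, vertices included. Two centers are \emph{neighbors} if they are consecutive on an edge or ray. For $g\ge1$ the \emph{corner pair} at $c_j$ consists of $c_j+2v_j$ and $c_j-2v_{j-1}$.

\begin{lemma}\label{graph}
The graph $\Gamma$ is connected, has first Betti number $g$, and has $k$ rays with distinct directions. Its angles are at least $\pi/3$, and $\lambda>0$ if $g\ge2$. Distinct centers are at distance at least $2$. If the distance equals $2$, then either they are neighbors, or they form the pair at an open corner and are not vertices.
\end{lemma}

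\begin{proof}
A tree with $g$ leaves divides $\triangle$ into $g$ faces, which gives the Betti number. Let $g\ne2$. Only centers on two edges or rays with a common vertex need to be checked. If these meet at an angle $\phi\ge\pi/3$, and the centers are at distances $2l,2m>0$ from the vertex, their squared distance is
\[
4(l^2+m^2-2lm\cos\phi)\ge4(l^2+m^2-lm)\ge4.
\]
Equality throughout requires $l=m=1$ and $\phi=\pi/3$, and this angle occurs only at the corners. These are open, by Lemma \ref{tree} or because $h=0$.

For $g=2$ the centers are the same as for $g=1$, and the pair at $c_3$ have become neighbors. Here $\cV=2$, so $\lambda>0$. If $p,p'$ are the leaves, the identity $\lambda\cC=\cV$ reads $\frac{\sqrt3}2(h(p)+h(p'))=2$. As $p$ and $p'$ are at distance at least $4$ from $c_1$ and $c_2$, and $h=0$ on side $1$, we get $\sqrt3\,\vartheta_j\le1$ for $j=1,2$. So $c_1$ and $c_2$ are open.
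\end{proof}

\subsection*{The limiting system}
We call the edges of the frame \emph{strong} and orient them along $v_j$. We call the edges of the tree \emph{weak}. Let $\bx$ be the following collection of unknowns:
\begin{itemize}
\item $x_p\in\C$ for each vertex, subject to $x_{c_1}=0$ and $x_{c_2}\in\R$;
\item $\theta_e\in\R$ and $a_e>0$ for each edge, subject to $a_e=A_j$ on the first edge of side $j$;
\item $y_e\in\C$ for each edge and ray, and $f_c\in\C$ for each corner.
\end{itemize}
Put $\alpha_e=a_e^{1/(n-1)}$ for a strong edge and $\alpha_e=0$ for a weak edge. Let $\Phi_0(\bx)$ be the list of the left-hand sides of
\begin{align}
y_e&=0&&\text{for each edge or ray,}\label{e1}\\
y_e+x_p-x_{p'}+|e|(\alpha_e+i\theta_e)v[e]&=0&&\text{for each edge, from $p$ to $p'$,}\label{e2}\\
f_c+\textstyle\sum_{\text{edges}}a_ev[c,e]&=0&&\text{at each corner $c$,}\label{e3}\\
a_{e^+}-a_{e^-}&=0&&\text{at each other vertex $p$ on side $j$,}\label{e4}\\
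a_{e^+}\theta_{e^+}-a_{e^-}\theta_{e^-}+\textstyle\sum_{\text{weak}}a_ev[p,e]\cdot\nu_j&=0&&\text{at the same vertices,}\label{e5}\\
\textstyle\sum_ea_ev[p,e]&=0&&\text{at each inner vertex $p$.}\label{e6}
\end{align}
Here $e^-$ and $e^+$ are the strong edges which end and begin at $p$. If $\Gamma$ has $V$ vertices and $E$ edges, there are $2V+4E+2k$ real equations. There are just as many real unknowns, because twice the number of corners is the number of sides plus three.

\begin{prop}\label{limit}
The map $\Phi_0$ has a zero $\bx_0$ at which its derivative is invertible. At this zero $f_c=f_c^0$. If $x(\cdot)$ is the affine interpolation of $(x_p)$ along the strong edges, and $p,p'$ is the pair at an open corner, then
\begin{equation}\label{gap}
(x(p)-x(p'))\cdot(p-p')>0 .
\end{equation}
\end{prop}

\begin{proof}
The equations \eqref{e4} form an invertible linear system for the free weights of the strong edges, and give $a_e=A_j$ on side $j$. With these weights fixed, the other equations form a square affine system in the other unknowns. It suffices to show that this system has exactly one solution when the weak weights may have any sign, and that they are positive at that solution. Indeed the derivative of $\Phi_0$ is then block triangular with invertible diagonal blocks.

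Equations \eqref{e1} and \eqref{e3} give $y_e=0$ and $f_c=f_c^0$. Put $\tilde x_p=x_p-Sp$. The component of \eqref{e2} along a strong edge says that $\tilde x\cdot v_j$ is constant on side $j$. By the normalization at $c_1$ and $c_2$, this means that $\tilde x$ vanishes at the corners and equals $\tilde h\nu_j$ on side $j$, for a piecewise affine function $\tilde h$. The other component of \eqref{e2} gives $\theta_e=Sv_j\cdot\nu_j+\tilde h'$. If there is no tree, \eqref{e5} gives $\tilde h=0$ and the solution is determined.

Otherwise \eqref{e6} says that $a_e=\tilde\lambda\beta_e$ on the tree for some $\tilde\lambda\in\R$, and \eqref{e5} says that $\tilde h=\tilde\lambda h^*$. On a weak edge, \eqref{e2} determines $\theta_e$ and requires
\begin{equation}\label{rigid}
(x_{p'}-x_p)\cdot v[e]=0 .
\end{equation}
Root the tree at a leaf. Each inner vertex is joined to its two children by edges with independent directions. Working from the other leaves toward the root, we see that the conditions \eqref{rigid} for all edges but the one at the root determine $x_p$ uniquely at the inner vertices. Since $(\beta_e)$ is balanced at these vertices,
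\[
\sum_{\text{weak}}\beta_e(x_{p'}-x_p)\cdot v[e]=\cV-\sum_{\text{leaves }p}\beta_e\,\tilde x_p\cdot v[p,e]=\cV-\tilde\lambda\,\cC .
\]
So the last condition holds exactly when $\tilde\lambda=\lambda$, and $\lambda>0$ by Lemma \ref{graph}.

We have found that $x(p)=Sp+h(p)\nu_j$ on side $j$. For $p=c_j+2v_j$ and $p'=c_j-2v_{j-1}$ we have $p-p'=-2v_{j+1}$ and $h(p)+h(p')=2\vartheta_j$. Also $\nu_j\cdot v_{j+1}=-\nu_{j-1}\cdot v_{j+1}=\sqrt3/2$. Hence the left side of \eqref{gap} equals $4\alpha_{j+1}-2\sqrt3\,\vartheta_j$, which is positive at an open corner.
\end{proof}

\section{Linear theory on Delaunay hypersurfaces}\label{S:del}

We use the notation of Appendix \ref{S:app}. Thus $r$ is the radius of the Delaunay hypersurface with small parameter $\sigma>0$, its period in the conformal coordinate $t$ is $2P$, and $b=\sigma r^{1-n}$, $q=r+b$, $\rho=r'/r$. By \eqref{system} and \eqref{forms}, the Jacobi operator $L=\Delta+|A|^2$ satisfies
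\begin{equation}\label{conj}
\begin{gathered}
r^{\frac{n+2}2}L\big(r^{\frac{2-n}2}\phi\big)=\cL\phi:=\phi''+\Delta_{\Sp^{n-1}}\phi-\tfrac{(n-2)^2}4\phi+W\phi,\\
W=\tfrac{n(n+2)}4r^2+\tfrac{n(3n-2)}4b^2 .
\end{gathered}
\end{equation}
On spherical harmonics of degree $j$ we have $\cL=\partial_t^2-m_j^2+W$, where $m_j=j+\frac{n-2}2$. Note that $m_1=\mu-\frac12$ and $m_2=\mu+\frac12$. The \emph{low} part of a function is its projection to the degrees $0$ and $1$, and the rest is its \emph{high} part. By Lemma \ref{delaunay}(ii), the integral of $W$ over a period is bounded while $P\to\infty$. So for small $\sigma$,
\begin{equation}\label{intW}
0\le\int_{t'}^tW\le C+\tfrac14(t-t')\qquad(t'\le t).
\end{equation}

\begin{prop}\label{piece}
Let $\sigma>0$ be small in terms of $n$, let $\ell\in\N\cup\{\infty\}$, and put $d(t)=\min(t,2\ell P-t)$. Suppose that $f$ is supported in $\{d\ge0\}$ and that $\|f\|_{C^{0,1/2}(Z_t)}\le e^{-\mu d(t)}$ for all $t$. Then $\cL\phi=f$ has a unique solution on $\R\times\Sp^{n-1}$ with the following two properties.
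\begin{enumerate}
\item The high part of $\phi$ is square integrable.
\item The low part of $\phi$ and its $t$-derivative vanish at $t=\ell P$ if $\ell<\infty$, and are $O(e^{-\mu t})$ as $t\to\infty$ if $\ell=\infty$.
\end{enumerate}
This solution satisfies $\|\phi\|_{C^{2,1/2}(Z_t)}\le Ce^{-\mu d(t)}$ for all $t$, with $C$ independent of $\sigma$ and $\ell$.
\end{prop}

\begin{proof}
The coefficients of $\cL$ are uniformly bounded with all their derivatives. By interior estimates it therefore suffices to bound $\|\phi(t,\cdot)\|_{L^2(\Sp^{n-1})}$ by $Ce^{-\mu d(t)}$.

\emph{The low part.} Consider one component, solving $\phi''=(m_j^2-W)\phi+f$ with $j\le1$. The quantity $y=(m_1^2\phi^2+\phi'^2)^{1/2}$ satisfies $|y'|\le(m_1+W/n)y+|f|$. If $y(T)=0$, then \eqref{intW} and Gronwall's inequality give
\[
y(t)\le C\int_t^Te^{(\mu-\frac14)(t'-t)}|f(t')|\,dt'\le Ce^{-\mu t}\qquad(t\le T\le\ell P).
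\]
For finite $\ell$ we take $T=\ell P$ and argue symmetrically for $t\ge\ell P$. For $\ell=\infty$ we let $T\to\infty$. A homogeneous solution satisfies $y(t)\le Ce^{(\mu-1/4)(T-t)}y(T)$, which gives both the convergence and the uniqueness.

\emph{The high part.} Translations orthogonal to the axis show that the positive periodic function $\psi=r^{(n-2)/2}q$ solves $\psi''=(m_1^2-W)\psi$. Hence for $j\ge2$ the operator $-\partial_t^2+m_j^2-W$ is bounded below on $L^2(\R)$ by $m_j^2-m_1^2\ge n+1$. This gives existence and uniqueness. Its Green function $G_j$ is nonnegative, by the maximum principle applied to the quotient of a solution by $\psi$. The resolvent identity then gives $0\le G_j\le G_2$.

To estimate $G_2$ we consider the Riccati equation $z'=z^2-m_2^2+W$. The function
\[
z_1=-\frac{\psi'}\psi=-m_1\,\rho\,\frac{r-b}{r+b}
\]
is odd, and satisfies $|z_1|\le m_1$ and $z_1'=z_1^2-m_1^2+W$. We have
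\[
(z_1+1)'-\big((z_1+1)^2-m_2^2+W\big)=2(m_1-z_1)\ge0 .
\]
Together with $W\ge0$, this shows that the region $z_1+1\le z\le m_2$ is preserved as $t$ decreases. Taking a limit of solutions with $z(T)=m_2$ as $T\to\infty$, we obtain a solution $z$ on $\R$ which stays in this region. The function $D=m_2-z$ takes values in $[0,n]$ and satisfies $D'=(m_2+z)D-W\ge2D-W$. By \eqref{intW},
\[
\int_{t'}^tz\ge\big(m_2-\tfrac14\big)(t-t')-C\qquad(t'\le t).
\]
So $\exp(-\int_0^tz)$ is the homogeneous solution which decays at $+\infty$. Since $W$ is even, its reflection is the one which decays at $-\infty$. Also $z(t)+z(-t)\ge2$, because $z_1$ is odd. Thus for $t'\le t$,
\[
G_2(t,t')=G_2(t',t)=\frac{\exp\big(-\int_{t'}^tz\big)}{z(t')+z(-t')}\le Ce^{-(\mu+\frac14)(t-t')}.
\]
By Minkowski's inequality, the $L^2(\Sp^{n-1})$ norm of the high part of $\phi(t,\cdot)$ is at most
\[
C\int_\R e^{-(\mu+\frac14)|t-t'|}e^{-\mu d(t')}\,dt'\le Ce^{-\mu d(t)},
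\]
where we used that $d$ is $1$-Lipschitz.
\end{proof}

\section{The initial hypersurfaces}\label{S:init}

In this section and the next two, only the combinatorial structure of the graph is used.

\begin{definition}\label{config}
A \emph{configuration} assigns a point $\bar p\in\C$ to each vertex $p$. To each edge or ray $e$ it assigns a parameter $\sigma_e>0$, a point $o_e\in\C$, a unit vector $\bar v_e\in\C$, and a number of periods $\ell_e$, which lies in $\N$ for an edge and is $\infty$ for a ray. If $p$ is the initial and $p'$ the terminal vertex of $e$, we define the directions and \emph{dislocations}
\begin{align*}
\bar v[p,e]&=\bar v_e,&\zeta[p,e]&=o_e-\bar p,\\
\bar v[p',e]&=-\bar v_e,&\zeta[p',e]&=o_e+2\ell_e(1+\eps_{\sigma_e})\bar v_e-\bar p'.
\end{align*}
Here $2(1+\eps_\sigma)$ is the translational period, and the second line is omitted for a ray. We require that the directions at each vertex make angles of at least $\pi/4$. The \emph{size} of the configuration is
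\[
\delta=\max\sigma_e+\max|\zeta[p,e]|^2 .
\]
\end{definition}

We always assume that $\delta$ is small in terms of $n$. The Delaunay piece of $e$ is the map $D_e=o_e+Y_{\sigma_e}[\bar v_e]$, restricted to the set where $d=\min(t,2\ell_eP_{\sigma_e}-t)$ is nonnegative. Near the end corresponding to $[p,e]$ it equals $\bar p+\zeta[p,e]+Y_{\sigma_e}[\bar v[p,e]](d,\Theta)$.

Let $S_p$ be a copy of the unit sphere, with position vector $N_0$ and Jacobi operator $L_0=\Delta_{\Sp^n}+n$. Around the point $\bar v[p,e]\in S_p$ we use the coordinates $(d,\Theta)$ given by $N_0=Y_0[\bar v[p,e]](d,\Theta)$. The caps $\{d\ge2\}$ have radius $\arcsin(\sech2)<\pi/8$, so they are disjoint.

\begin{definition}
The manifold $M$ is obtained from the spheres $S_p$ with the caps $\{d>4\}$ removed, and the cylinders $\{d\ge2\}$ of the pieces $D_e$, by identifying the regions $\{2\le d\le4\}$ through the coordinates $(d,\Theta)$. The immersion $X:M\to\R^{n+1}$ equals $\bar p+N_0$ on $S_p$ outside the caps $\{d\ge3\}$. On the cylinders it is
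\[
X=(1-\chi_3(d))(\bar p+N_0)+\chi_3(d)D_e .
\]
We write $N$ for its normal, $L$ for its Jacobi operator, and $M_e$ for the part $\{d\ge4\}$ of the cylinder of $e$, where $X=D_e$.
\end{definition}

If $T\ge4$ and $\delta$ is small in terms of $T$, the coordinates identify $S_p$ minus the caps $\{d>T\}$ with a domain $K_p(T)\subset M$. By Lemma \ref{delaunay}(i),
\begin{equation}\label{close}
\Big\|X-\bar p-N_0-\sum_e\chi_3(d)\,\zeta[p,e]\Big\|_{C^5(K_p(T))}\le C(T)\max_e\sigma_e .
\end{equation}

\begin{definition}[The norms]
On each cylinder put $\omega=r^{(2-n)/2}e^{-\mu d}$. For $j=0,2$ let $\|u\|_j$ be the supremum of the quantities
\[
\|u\|_{C^{j,1/2}(K_p(5))}\qquad\text{and}\qquad r(t)^{2-j}\,\omega(t)^{-1}\|u\|_{C^{j,1/2}(Z_t)}
\]
over all vertices, all edges and rays, and all $t$ with $d(t)\ge5$.
\end{definition}

Since $|\rho|\le1$ and $r(0)\ge\frac12$, we have $e^{-d}\le2r$. Therefore
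\begin{equation}\label{omega}
\omega\le Cr^{3/2}.
\end{equation}

\begin{definition}[The extended substitute kernel]
Given vectors $\xi[p,e]\in\C$ at the attachments and $\eta[p]\in\C$ at the vertices, we define functions on $M$, supported in $\bigcup K_p(4)$, by
\[
w[\xi]=\sum_{[p,e]}L_0\big(\chi_3(d)\,\xi[p,e]\cdot N_0\big),\qquad \bar w[\eta]=\sum_p\chi^p\,\eta[p]\cdot N_0 .
\]
Here $\chi^p=1-\sum_e\chi_2(d)$ on $S_p$. We use maximum norms for $\xi$ and $\eta$.
\end{definition}

Since $\chi^p=1$ outside the caps $\{d\ge2\}$, we have
\begin{equation}\label{posdef}
\int_{S_p}\chi^p\,(\eta[p]\cdot N_0)^2\ge c\,|\eta[p]|^2 .
\end{equation}

\begin{lemma}\label{errors}
For $\|u\|_2\le c$, the map $X_u=X+uN$ is an immersion whose mean curvature satisfies
\[
nH_u=n-w[\zeta]+E_0-Lu+Q(u).
\]
Here $\|E_0\|_0\le C\delta$, $Q(0)=0$, and
\[
\|Q(u)-Q(u')\|_0\le C(\|u\|_2+\|u'\|_2)\,\|u-u'\|_2 .
\]
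\end{lemma}

\begin{proof}
The mean curvature of $X$ is $1$ except where $3\le d\le4$. There we use \eqref{close} and expand around the round sphere. Tangential variations do not change a constant mean curvature to first order, so the term $\chi_3(d)\zeta$ contributes $-w[\zeta]$ to $nH$. The remainder $E_0$ is $O(\delta)$.

Let $Q(u)$ be the Taylor remainder of $nH_u$ after the linear term $-Lu$. The estimate is standard on $K_p(5)$. On $Z_t$, the dilated immersion $r(t)^{-1}X$ has uniformly bounded derivatives and induces a metric uniformly equivalent to the product metric. By \eqref{omega}, $u/r(t)$ is small there. Scaling back gives
\[
\|Q(u)-Q(u')\|_{C^{0,1/2}(Z_t)}\le Cr^{-3}\omega^2(\|u\|_2+\|u'\|_2)\,\|u-u'\|_2 ,
\]
and $r^{-3}\omega^2\le Cr^{-2}\omega$ by \eqref{omega}.
\end{proof}

\section{The linearized equation}

We first say what continuous dependence on the configuration means. Keep the graph and the numbers $\ell_e$ fixed. The manifolds $M$ of nearby configurations can be identified by invariant diffeomorphisms which depend continuously on the parameters, and which preserve $t$ far out on the rays. We say that a sequence of functions converges if its norms $\|\cdot\|_j$ are bounded and it converges in $C^j$ on compact sets. Here $j=0$ for right-hand sides and $j=2$ for solutions.

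\begin{prop}\label{linear}
For each configuration of sufficiently small size there is a linear map $\cR:E\mapsto(u,\xi,\eta)$, defined for invariant $E$ with $\|E\|_0<\infty$, such that $u$ is invariant and
\[
Lu=E+w[\xi]+\bar w[\eta],\qquad \|u\|_2+|\xi|+|\eta|\le C\|E\|_0 .
\]
Moreover $\cR E$ is jointly continuous in $E$ and the configuration.
\end{prop}

\begin{proof}
We construct an approximate inverse in three steps, each of which preserves invariance. Let $\|E\|_0=1$.

\emph{Step 1.} On the cylinder of $e$, apply Proposition \ref{piece} to $f=r^{(n+2)/2}\chi_6(d)E$. With $\phi$ the solution, put $u_e=\chi_5(d)\,r^{(2-n)/2}\phi$. Then $\|\sum u_e\|_2\le C$, and $Lu_e=E$ where $d\ge7$. So $E'=E-\sum_eLu_e$ is supported in $\bigcup K_p(7)$ and $\|E'\|_0\le C$.

\emph{Step 2.} Regard $E'$ as a function on each $S_p$. The kernel of $L_0$ consists of the linear functions, and the invariant ones are the functions $\eta\cdot N_0$ with $\eta\in\C$. By \eqref{posdef} there is a unique $\eta[p]\in\C$ for which $E'+\bar w[\eta]$ is orthogonal to this kernel. Let $\varphi$ be the solution of $L_0\varphi=E'+\bar w[\eta]$ which is orthogonal to the kernel. Then $|\eta[p]|+\|\varphi\|_{C^{2,1/2}(S_p)}\le C$. On the caps $\{d>7\}$ we have $L_0\varphi=0$, so $\varphi$ is bounded in $C^3$ on the caps $\{d\ge8\}$.

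At $v=\bar v[p,e]$ put $\xi[p,e]=-\varphi(v)v-\nabla\varphi(v)$. This vector lies in $\C$ by invariance. The function
\[
\varphi_p=\varphi+\sum_e\chi_3(d)\,\xi[p,e]\cdot N_0
\]
vanishes together with its gradient at each $\bar v[p,e]$. On $S_p$ it satisfies
\[
L_0\varphi_p=E'+w[\xi]+\bar w[\eta],\qquad \|\varphi_p\|_{C^{2,1/2}(Z_d)}\le Ce^{-2d}\quad(d\ge5).
\]

\emph{Step 3.} For $T\ge9$, multiply $\varphi_p$ by $1-\chi_T(d)$ on each cap. This gives a function $u_p$ on $M$ supported in $K_p(T+1)$. If $\delta$ is small in terms of $T$, then $r$ and $\omega$ are comparable to $e^{-d}$ and $e^{-3d/2}$ for $d\le T+3$, with constants independent of $T$. Hence $\|u_p\|_2\le C$, and the cutoff changes $L_0\varphi_p$ by a function of norm at most $Ce^{-T/2}$. By \eqref{close}, $\|(L-L_0)u_p\|_0\le C(T)\delta^{1/2}$.

The function $u=\sum u_e+\sum u_p$ therefore satisfies
\[
\|Lu-E-w[\xi]-\bar w[\eta]\|_0\le Ce^{-T/2}+C(T)\delta^{1/2}.
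\]
We fix $T$, and then the bound on $\delta$, so that the right side is at most $\frac12$. A Neumann series now gives $\cR$.

Every operation in the three steps is either explicit, or solves a linear problem which has a unique solution with a uniform bound. By the Arzel\`a--Ascoli theorem and uniqueness, each is continuous in the sense above. The Neumann series converges geometrically and uniformly in the configuration, so $\cR$ is continuous too.
\end{proof}

\section{The geometric principle}\label{S:gp}

A \emph{waist} is a sphere $\{t\}\times\Sp^{n-1}$ in a cylinder of $M$ where $t$ is an odd multiple of $P_{\sigma_e}$. The waists divide $M$ into compact \emph{cells}. For an immersion $X_u$, let $F[p,e]$ be the force \eqref{force} through the waist of $e$ nearest to $p$, with the conormal pointing away from $p$. If $u$ is invariant then $F[p,e]\in\C$.

\begin{theorem}\label{gluing}
There are $\delta_0,C>0$, depending only on $n$, with the following property. To each configuration of size $\delta\le\delta_0$ one can assign an invariant function $u$ and vectors $\xi[p,e]\in\C$ such that:
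\begin{enumerate}
\item $\|u\|_2+|\xi|\le C\delta$.
\item $|F[p,e]-\sigma_e\bar v[p,e]|\le C\delta\,\sigma_e$ at each attachment.
\item $\xi$ and $F$ depend continuously on the configuration.
\item If $\zeta+\xi=0$, and $\sum_eF[p,e]=0$ at each vertex, then $X_u$ is smooth and has $H\equiv1$.
\item If $C\delta\le\sigma_e^{1/(2n)}$, then $X_u$ is injective on $M_e$.
\end{enumerate}
\end{theorem}

The error in (2) is relative to $\sigma_e$, however small $\sigma_e$ is compared with the other parameters. This is what allows us to use several scales.

\begin{proof}
By Lemma \ref{errors} and Proposition \ref{linear}, the map sending $u$ to the first component of $\cR(E_0+Q(u))$ is a contraction of a ball $\|u\|_2\le C\delta$ of invariant functions. At its fixed point put $(u,\xi,\eta)=\cR(E_0+Q(u))$. Then (1) holds, and
\begin{equation}\label{reduced}
nH_u=n-w[\zeta+\xi]-\bar w[\eta].
\end{equation}
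The iterates starting from $u=0$ depend continuously on the configuration and converge uniformly, which gives (3).

By (1) and \eqref{omega},
\begin{equation}\label{usmall}
|u|+|\partial_tu|+|\nabla_\Theta u|\le C\delta\,r^{3/2}\qquad\text{on }M_e .
\end{equation}
The radius $s$ of a waist satisfies $s^{n-1}\le2\sigma_e$. After dilation by $1/s$, the immersions $X_u$ and $X$ differ by $O(\delta)$ in $C^1$ along the waist. So the first integral in \eqref{force} changes by $O(\delta s^{n-1})$. The second integral depends only on the boundary, by Stokes' theorem, and changes by $O(\delta s^n)$. The force for $X$ is $\sigma_e\bar v[p,e]$, and (2) follows.

Under the hypotheses of (4), apply the balancing formula \eqref{balance} to the cell of $p$. By \eqref{reduced} we get $\int\chi^p(\eta[p]\cdot N_0)N_u=0$, where $N_u$ is the normal of $X_u$ and we integrate in the metric of $X_u$. On the support of $\chi^p$ these are within $C\delta^{1/2}$ of $N_0$ and the round metric. Taking the inner product with $\eta[p]$ and using \eqref{posdef}, we find $\eta[p]=0$. Thus $H_u\equiv1$, and $X_u$ is smooth by elliptic regularity.

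For (5), note that by \eqref{forms} we have on $M_e$
\[
X_u=o_e+(\kappa-u\rho)\,\bar v_e+(r+uq)\,\Theta,\qquad r+uq>0 .
\]
It is therefore enough that $\kappa-u\rho$ increase strictly in $t$ for each $\Theta$. By \eqref{usmall} its derivative is at least $rq-C\delta r^{3/2}$. Treating $r\ge\sigma_e^{1/n}$ and $r\le\sigma_e^{1/n}$ separately, we see that $q=r+\sigma_er^{1-n}\ge\sigma_e^{1/(2n)}r^{1/2}$. This proves (5), after enlarging $C$.
\end{proof}

\section{The Main Theorem}\label{S:main}

Fix $g\ge0$ and $k\ge3$, and let $\Gamma$, $\Phi_0$ and $\bx_0$ be as in Section \ref{S:graphs}. From now on constants may depend on these. Let $\tau>0$ be small and put $\eps=\eps_\tau$. By Lemma \ref{delaunay}(iii), as $\tau\to0$ we have
\begin{equation}\label{scales}
\eps^n\le\tau=o(\eps),\qquad \eps_{a\tau}/\eps\to a^{1/(n-1)},\qquad \eps_{a\tau\eps}/\eps\to0,
\end{equation}
locally uniformly in $a\in(0,\infty)$.

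\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the configurations.} For $\bx$ in a small closed ball $B$ around $\bx_0$ we define a configuration as follows. We put $\bar p=p+\eps x_p$, and $o_e=\bar p+\eps y_e$ where $p$ is the initial vertex of $e$. For an edge we put $\ell_e=|e|/2$ and $\bar v_e=e^{i\eps\theta_e}v[e]$. The remaining data are
\begin{align*}
\sigma_e&=\tau a_e&&\text{for a strong edge,}\\
\sigma_e&=\tau\eps a_e&&\text{for a weak edge,}\\
\sigma_e\bar v_e&=\tau f_c&&\text{for the ray at the corner $c$,}\\
\sigma_e=\tau\eps^2,\quad\bar v_e&=v[e]&&\text{for an extra ray.}
\end{align*}
If $B$ and $\tau$ are small, the angle condition of Definition \ref{config} holds by Lemma \ref{graph}. By \eqref{scales}, the quotients $\zeta/\eps$ converge uniformly on $B$. The limit is the left side of \eqref{e1} at an initial vertex, and the left side of \eqref{e2} at a terminal vertex. In particular
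\begin{equation}\label{size}
\delta=O(\tau+\eps^2)=o(\eps),
\end{equation}
so Theorem \ref{gluing} applies.

\emph{Step 2: solving the equations.} Put $F_p=\sum_eF[p,e]$. Let $\Phi_\tau(\bx)$ be the list of the following quantities:
\begin{itemize}
\item $\eps^{-1}(\zeta+\xi)[p,e]$ at each attachment;
\item $\tau^{-1}F_c$ at each corner;
\item $\tau^{-1}F_p\cdot v_j$ and $(\tau\eps)^{-1}F_p\cdot\nu_j$ at each other vertex on side $j$;
\item $(\tau\eps)^{-1}F_p$ at each inner vertex.
\end{itemize}
The map $\Phi_\tau$ is continuous on $B$. By Theorem \ref{gluing} and \eqref{size}, we have $\xi=o(\eps)$ and
\[
F[p,e]=\begin{cases}
\tau a_e(1+i\eps\theta_e)\,v[p,e]+o(\tau\eps)&\text{for a strong edge,}\\
\tau\eps a_e\,v[p,e]+o(\tau\eps)&\text{for a weak edge,}\\
\tau f_c+o(\tau\eps)&\text{for the ray at $c$,}\\
o(\tau\eps)&\text{for an extra ray.}
\end{cases}
\]
Comparing with \eqref{e1}--\eqref{e6}, we see that $\Phi_\tau\to\Phi_0$ uniformly on $B$. By Proposition \ref{limit}, $\Phi_0$ has degree $\pm1$ on every sufficiently small ball around $\bx_0$. So for small $\tau$ the map $\Phi_\tau$ has a zero $\bx_\tau$, and we can choose it so that $\bx_\tau\to\bx_0$.

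By Theorem \ref{gluing}(4), the corresponding immersion $X_u$ has $H\equiv1$. It is invariant. On the cylinder of a ray it is a normal graph over $D_e$ of a function which decays like $e^{-\mu t}$ in $C^2$. Hence it is proper and complete, with $k$ Delaunay ends. The manifold $M$ is orientable, and is built from spheres and tubes along a connected graph with first Betti number $g$ and $k$ rays. So it is diffeomorphic to $M_{g,k}$.

\emph{Step 3: the cells as $\tau\to0$.} By \eqref{scales}, $\sigma_e\ge\tau\eps^2\ge\eps^{2n}$ for every $e$. By \eqref{size} and Theorem \ref{gluing}(5), $X_u$ is then injective on each $M_e$.

The cells of $M$ correspond to the centers $z$ of $\Gamma$. Let $\bar z=\bar p$ if $z$ is a vertex $p$, and otherwise let $\bar z=o_e+2m(1+\eps_{\sigma_e})\bar v_e$, where $z$ lies on $e$ at distance $2m$ from the initial vertex. Then $\bar z\to z$. For $z$ on the frame, \eqref{e1}, \eqref{e2} and $\bx_\tau\to\bx_0$ give
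\begin{equation}\label{centers}
\bar z=z+\eps\,x(z)+o(\eps),
\end{equation}
with $x(\cdot)$ as in Proposition \ref{limit}.

Define the \emph{$T$-core} of the cell of $z$ to be $K_p(T)$ if $z=p$ is a vertex, and $\{|t-2mP_{\sigma_e}|\le T\}$ otherwise. Let $\Sigma_z$ be the unit sphere centered at $z$. Lemma \ref{delaunay}, \eqref{close} and Theorem \ref{gluing}(1) give the following, for fixed $z$ and $T$.
\begin{enumerate}
\item[(a)] On the $T$-core, $X_u$ converges in $C^1$ to an embedding into $\Sigma_z$. If $z$ is not a vertex, the image lies within $O(\delta)=o(\eps)$ of the unit sphere centered at $\bar z$.
\item[(b)] The image of the rest of the cell lies within $Ce^{-T/2}+o(1)$ of the points where $\Sigma_z$ touches the spheres of the neighbors of $z$.
\end{enumerate}

\emph{Step 4: embeddedness.} Suppose that, along a sequence $\tau\to0$, two distinct points of $M$ have the same image. They do not lie in the same $M_e$. Each $X_u(M_e)$ stays within distance $2$ of its axis, and the directions of the rays have distinct limits, so the common images stay bounded. After passing to a subsequence, the two points lie in the cells of fixed centers $z$ and $z'$. Their common image converges to a point $y\in\Sigma_z\cap\Sigma_{z'}$.

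Suppose that $y$ is the point of contact of the spheres of two neighbors on $e$. As distinct centers are at distance at least $2$, no third sphere contains $y$. By (a) and (b) both points then lie in $M_e$ for small $\tau$, a contradiction.

Otherwise, by (b), both points lie in the $T$-cores for some fixed $T$. By (a) we have $z\ne z'$. So $|z-z'|=2$ and $z,z'$ are not neighbors. By Lemma \ref{graph} they form the pair at an open corner and are not vertices. Now \eqref{gap} and \eqref{centers} give $|\bar z-\bar z'|\ge2+c\eps$. By (a) the images of the two cores are disjoint for small $\tau$, again a contradiction.

Thus for all small $\tau$ the proper immersion $X_u$ is injective, and hence an embedding.
\end{proof}

\appendix

\section{Delaunay hypersurfaces}\label{S:app}

We recall the standard parametrization, as in \cite[Appendix A]{BK2}. For small $\sigma>0$ let $r=r_\sigma$ be the nonconstant periodic solution of
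\[
(r')^2=r^2(1-q^2),\qquad q=r+b,\qquad b=\sigma r^{1-n},
\]
which has its maximum at $t=0$. It is even, has period $2P=2P_\sigma$, and decreases on $[0,P]$. With $\rho=r'/r$ we have
\begin{equation}\label{system}
r'=\rho r,\qquad b'=(1-n)\rho b,\qquad \rho'=-q\,(r-(n-1)b),\qquad \rho^2+q^2=1 .
\end{equation}
Define $\kappa$ by $\kappa'=rq$ and $\kappa(0)=0$. For a unit vector $v$, and $\Theta$ in the unit sphere of $v^\perp$, put
\[
Y_\sigma[v](t,\Theta)=\kappa(t)\,v+r(t)\,\Theta .
\]
This is an embedding with $H\equiv1$. Its normal, metric and second fundamental form satisfy
\begin{equation}\label{forms}
N=-\rho v+q\Theta,\qquad Y_\sigma^*g_{\R^{n+1}}=r^2(dt^2+g_{\Sp^{n-1}}),\qquad r^2|A|^2=nr^2+n(n-1)b^2 .
\end{equation}
We define $\eps_\sigma=\kappa(P)-1$, so that the translational period is $2(1+\eps_\sigma)$. We also put $Y_0[v]=\tanh t\;v+\sech t\;\Theta$, which parametrizes the unit sphere minus $\pm v$.

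\subsection*{The force}
Let $\gamma$ be a closed hypersurface of an immersed hypersurface, with unit conormal $\nu$. Let $K$ be an $n$-chain in $\R^{n+1}$ bounded by $\gamma$, with compatibly oriented normal $N_K$. Following \cite{KKS}, the force through $\gamma$ is
\begin{equation}\label{force}
F(\gamma)=\frac1{|\Sp^{n-1}|}\Big(\int_\gamma\nu-n\int_KN_K\Big).
\end{equation}
For a sphere $\{t\}\times\Sp^{n-1}$ in $Y_\sigma[v]$, with $\nu$ in the direction of increasing $t$, it equals $(r^{n-1}q-r^n)v=\sigma v$. For a compact domain $\Omega$ with outward conormal, the identity $\Delta X=-nHN$ and the divergence theorem give the balancing formula
\begin{equation}\label{balance}
\int_\Omega n(H-1)N=-|\Sp^{n-1}|\sum_{\gamma\subset\partial\Omega}F(\gamma).
\end{equation}

\subsection*{The limit $\sigma\to0$}
The following facts are known from \cite{Ka1,MP} for $n=2$ and \cite{BK2} for $n\ge3$. We include a proof which covers both cases.

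\begin{lemma}\label{delaunay}
For small $\sigma>0$ the following hold.
\begin{enumerate}
\item[(i)] All derivatives of $r,b,\rho$ are bounded independently of $\sigma$. On compact intervals, $Y_\sigma-Y_0=O(\sigma)$ in every $C^j$ norm.
\item[(ii)] $P\to\infty$ as $\sigma\to0$, and $r(t)\le Ce^{-(t-t')/2}r(t')$ for $0\le t'\le t\le P$. Consequently $q\le Ce^{-\dist(t,P\mathbb Z)/2}$.
\item[(iii)] As $\sigma\to0$, we have $\eps_\sigma/(\sigma\log\frac1\sigma)\to1$ if $n=2$, and $\eps_\sigma/\sigma^{1/(n-1)}\to T_n\in(0,\infty)$ if $n\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The system \eqref{system} is polynomial and does not contain $\sigma$, and $r,b,|\rho|\le1$. The values $r(0)$ and $r(P)$ are the two roots of $q=1$. So $(r,b,\rho)$ equals $(1,0,0)+O(\sigma)$ at $t=0$, and tends to $(0,1,0)$ at $t=P$. The solutions with these limiting initial data have $r=\sech t$, $b=0$, and $r=0$, $b=\sech((n-1)t)$, respectively. This proves (i).

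Since $r(P)\to0$ and $|\rho|\le1$, we have $P\to\infty$. The limits just described give $r(3)\le\frac14$ and $b(P-3)\le\frac14$. By monotonicity, $q\le\frac12$ and hence $\rho\le-\frac12$ on $[3,P-3]$. This proves (ii).

For (iii), let $t_*\in(0,P)$ be the point where $r=(n-1)b$. There $r$ and $b$ are comparable to $\sigma^{1/n}$. Hence $\rho(t_*)=-1+O(\sigma^{2/n})$, and (ii) gives $\int_0^{t_*}b^2+\int_{t_*}^Pr^2=O(\sigma^{2/n})$. Using $rq=-\rho'+(n-1)bq$ on $[0,t_*]$, we obtain
\[
\eps_\sigma=\int_0^Prq-1=(n-1)\int_0^{t_*}rb+\int_{t_*}^Prb+O(\sigma^{2/n}).
\]
If $n=2$ then $rb=\sigma$, so $\eps_\sigma=\sigma P+O(\sigma)$. Moreover
\[
0\le P-\log\frac{r(0)}{r(P)}=\int_0^P(1+\rho)\le\int_0^Pq^2\le C,
\]
so $P=\log\frac1\sigma+O(1)$.

If $n\ge3$ then $rb=\sigma r^{2-n}$, and the integral over $[0,t_*]$ is $O(\sigma^{2/n})$ by (ii). This is $o(\sigma^{1/(n-1)})$. The integral over $[t_*,P]$ equals
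\[
r(P)\,b(P)\int_0^{P-t_*}\Big(\frac{b(P-t)}{b(P)}\Big)^{\frac{n-2}{n-1}}dt .
\]
Here $b(P)\to1$, $r(P)/\sigma^{1/(n-1)}\to1$ and $P-t_*\to\infty$. By (ii) and dominated convergence, the last integral tends to $T_n=\int_0^\infty\sech^{(n-2)/(n-1)}((n-1)t)\,dt$.
\end{proof}

\end{document}
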